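\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}

\def\al{\alpha}
\def\lm{\lambda}
\def\Lm{\Lambda}
\def\Om{\Omega}
\def\ep{\varepsilon}
\def\w{\wedge}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\ft{\mathfrak{t}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Isospectral metrics on spheres and the sign of the curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Isospectral metrics, Positive sectional curvature, Torus action}
\subjclass[2020]{58J53, 53C20, 53C21}

\begin{abstract}
We construct pairs of isospectral metrics on $S^n$, $n\geq 5$, such that one has positive curvature operator while the other has arbitrarily negative sectional curvature at some point. For $n\geq 7$ such pairs can be joined by an isospectral deformation. Hence one cannot hear whether a closed manifold is positively curved. The construction applies to every closed manifold of dimension at least $5$ with an effective isometric $\T^3$ action. We also show that pinching conditions, and the positivity of the Ricci and scalar curvatures, are inaudible.
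\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem in spectral geometry is to decide which curvature properties of a closed Riemannian manifold are audible, i.e.\ determined by the eigenvalues of the Laplacian on functions. The heat invariants give some positive answers. For instance, constant sectional curvature is audible in dimensions up to $5$ \cite{Tanno1973}. A negative answer requires isospectral manifolds with different local geometry, so Sunada's covering method \cite{Sunada1985} is of no use. The first closed examples of this kind were found by Gordon \cite{Gordon1993}, and many others have since been obtained by varying the connection form of a torus action. Among them are isospectral deformations along which the maximum of the scalar curvature changes \cite{GGSWW1998}, and isospectral metrics on spheres \cite{Gordon2001,Schueth2001}. The latter can be taken close to the round metric, and then all of them are positively curved.

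For manifolds with boundary, Gordon and Szab\'o showed that the spectrum does not determine whether the sectional curvature is negative \cite{GordonSzabo2002}. Several curvature properties are known to be inaudible for closed manifolds too, cf.\ \cite{AriasMarcoSchueth2010,GordonSzabo2002,Szabo1999}, but as far as we know it has remained open whether a closed manifold of positive sectional curvature can be isospectral to one which is not positively curved. In this paper we show that it can, in every dimension $n\geq 5$, and that the curvature of the second manifold can be as negative as one likes.\\

\noindent\textbf{Outline of paper.}
All manifolds are connected and all metrics are smooth. Two metrics are called isospectral if their Laplacians on functions have the same eigenvalues with the same multiplicities. We regard the curvature tensor $R_g$ as a quadratic form on bivectors, so that $R_g(X\w Y)=\sec_g(X,Y)|X\w Y|^2$. Our main result is the following:

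\begin{Th}\label{maintheorem}
Let $(M^n,g)$, $n\geq 5$, be a closed Riemannian manifold with an effective isometric action of $\T^3$, and let $\ep,K>0$. Then there are isospectral metrics $g_+$ and $g_-$ on $M$, with $\|g_\pm-g\|_{C^1}<\ep$, such that
\begin{equation}\label{lower}
R_{g_+}(\sigma)\geq R_g(\sigma)-\ep|\sigma|_g^2\ \text{ for all }\sigma\in\Lm^2TM,\qquad \min\sec_{g_-}<-K.
\end{equation}
There is also such a pair satisfying instead
\begin{equation}\label{upper}
R_{g_+}(\sigma)\leq R_g(\sigma)+\ep|\sigma|_g^2\ \text{ for all }\sigma\in\Lm^2TM,\qquad \max\sec_{g_-}>K.
\end{equation}
\end{Th}

When $g$ is the round metric on $S^n$, this gives a metric whose curvature operator is bounded below by a constant arbitrarily close to $1$, and which is isospectral to a metric with some sectional curvature below $-K$. So positive curvature operator, positive sectional curvature and non-negative sectional curvature are all inaudible, and so is every lower bound on the sectional curvature. With a little more symmetry the change takes place continuously:

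\begin{Th}\label{deformationtheorem}
Let $g$ be the round metric on $S^n$, $n\geq 7$, and let $\ep,K>0$. Then there is a smooth path of isospectral metrics on $S^n$, all within $\ep$ of $g$ in the $C^1$ norm, whose endpoints $g_+$ and $g_-$ satisfy (\ref{lower}). In particular, isospectral deformations do not preserve positive sectional curvature.
\end{Th}

The dimensions $5$ and $7$ are those in which Schueth found isospectral pairs and isospectral deformations on spheres \cite{Schueth2001}. Our proofs rest on two known tools. One is her formulation of Gordon's torus method. The other is the logarithmic cut-off, which changes the curvature along a submanifold with an arbitrarily small error nearby, cf.\ \cite{BarHanke2022}. The new ingredient is a pair of connection forms whose curvatures vanish along an orbit, with first derivatives given there by $2\times 2$ matrices. The largest operator norm of these matrices is the same for both forms, but the largest Hilbert-Schmidt norm is not, and we arrange for the latter to govern the sign of the curvature.

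Section \ref{preliminaries} contains these two tools, with proofs. In Section \ref{proofs} we prove Theorems \ref{maintheorem} and \ref{deformationtheorem}, and we deduce from the same computation that no pinching condition is audible, see Theorem \ref{pinchingtheorem}.

In Section \ref{examples} we apply Theorem \ref{maintheorem} to other positively curved manifolds and to other curvature conditions, and we give a version for balls in hyperbolic space.

In Section \ref{riccisection} we show, using a different choice of connection forms, that positive Ricci curvature and positive scalar curvature are inaudible on the same class of manifolds.

Our method says nothing about dimensions $n\leq 4$, nor about closed manifolds of negative curvature, which have no torus actions.

\section{Preliminaries}\label{preliminaries}

We refer to \cite{Besse1987} for background on curvature and on Riemannian submersions. For $1$-forms we write $\al\theta:=\frac12(\al\otimes\theta+\theta\otimes\al)$.

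\subsection{Changing the curvature along a submanifold}

An algebraic curvature tensor is a quadratic form on bivectors satisfying the first Bianchi identity. It is determined by its values on decomposable bivectors. If $\phi$ and $\psi$ are $2$-forms with $\phi\w\psi=0$, then $\sigma\mapsto\phi(\sigma)\psi(\sigma)$ is an algebraic curvature tensor. In local coordinates
\begin{equation}\label{coordinates}
(R_g)_{ijkl}=\tfrac12\big(\partial_j\partial_kg_{il}+\partial_i\partial_lg_{jk}-\partial_i\partial_kg_{jl}-\partial_j\partial_lg_{ik}\big)+Q_{ijkl}(g,\partial g),
\end{equation}
where $Q$ depends smoothly on its arguments.

Let $S$ be a closed submanifold of a closed manifold $(M,g)$ with a tubular neighbourhood $S\times B$, where $B\subset\R^d$ is a ball with coordinates $u=(u_1,\dots,u_d)$. Let $q$ be a smooth symmetric $2$-tensor on $S\times B$ with $q=O(|u|^2)$. Along $S$ the second derivatives of $q$ form a tensor. Replacing $g$ by $q$ in the second order part of (\ref{coordinates}) therefore defines an algebraic curvature tensor $P_q$ along $S$, and
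\begin{equation}\label{linearised}
P_q(X\w Y)=(\partial_X\partial_Yq)(X,Y)-\tfrac12(\partial_X^2q)(Y,Y)-\tfrac12(\partial_Y^2q)(X,X).
\end{equation}
We also write $P_q$ for any continuous extension of it to $S\times B$.

Fix a smooth function $\chi_0:\R\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For small $\delta>0$ put
\begin{equation}\label{cutoff}
\chi:=\chi_0\Big(\frac{\log|u|}{\log\delta}\Big).
\end{equation}
This defines a smooth function on $M$, equal to $1$ for $|u|\leq\delta^2$ and supported in $\{|u|\leq\delta\}$. The following is a quantitative case of the local flexibility principle in \cite{BarHanke2022}.

\begin{Prop}\label{cutoffprop}
Let $q=O(|u|^2)$ and $q_2,q_3=O(|u|^3)$ be smooth symmetric $2$-tensors on $S\times B$ which do not depend on $\delta$, and set
\[g_\delta:=g+\chi q+\chi^2q_2+\chi^3q_3.\]
Then, as $\delta\to0$, we have $g_\delta\to g$ in $C^1$ and
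\[R_{g_\delta}=R_g+\chi P_q+o(1)\]
uniformly on $M$.
\end{Prop}

\begin{proof}
We work in finitely many product charts on $\{|u|\leq\delta\}$. For $k=1,2$ we have
\[|\partial^k\chi|\leq C|u|^{-k}|\log\delta|^{-1}.\]
It follows that $g_\delta-g$ and its first derivatives are $O(\delta)$, and that
\[\partial^2(\chi q)=\chi\,\partial^2q+O(|\log\delta|^{-1}),\qquad \partial^2(\chi^2q_2+\chi^3q_3)=O(\delta).\]
On the support of $\chi$, both $\partial^2q$ and $P_q$ differ from their values at $u=0$ by $o(1)$. The result now follows from (\ref{coordinates}).
\end{proof}

\subsection{Torus actions and connection forms}

Let a torus $T$ act isometrically on a closed manifold $(M,g)$, and regard the elements of its Lie algebra $\ft$ as Killing vector fields. A $\ft$-valued $1$-form $\lm$ on $M$ is called admissible if it is $T$-invariant and vanishes on vectors tangent to the $T$-orbits. It then determines a $T$-invariant metric
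\begin{equation}\label{twist}
g_\lm(X,Y):=g\big(X+\lm(X),Y+\lm(Y)\big).
\end{equation}
Where the action is free, passing from $g$ to $g_\lm$ adds $\lm$ to the connection form and changes neither the metric on the orbits nor the metric on the quotient. The next result is due to Schueth \cite{Schueth2001}, building on \cite{Gordon2001}.

\begin{Prop}\label{torusprop}
Let $\lm$ and $\lm'$ be admissible. Suppose that for each $\mu\in\ft^*$ there is an isometry $F_\mu$ of $g$, commuting with $T$, such that $F_\mu^*(\mu\circ\lm')=\mu\circ\lm$. Then $g_\lm$ and $g_{\lm'}$ are isospectral.
\end{Prop}

\begin{proof}
The endomorphism $N:X\mapsto\lm(X)$ of $TM$ satisfies $N^2=0$. Hence $1+N$ has determinant $1$ and inverse $1-N$. So $g_\lm$ has the same volume measure as $g$, and $|df|_{g_\lm}=|df\circ(1-N)|_g$.

The Sobolev space $H^1(M,\C)$ is the Hilbert sum of the weight spaces
\[H_\mu=\{f\ |\ Zf=i\mu(Z)f\text{ for all }Z\in\ft\}.\]
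By $T$-invariance these are mutually orthogonal for the $L^2$ product and for the Dirichlet forms of $g_\lm$ and $g_{\lm'}$. For $f\in H_\mu$ we have
\[\int_M|df|^2_{g_\lm}=\int_M|df-if\,\mu\circ\lm|_g^2,\]
and likewise for $\lm'$. Thus $F_\mu^*$ is a bijection of $H_\mu$ which preserves the $L^2$ norm and takes the Dirichlet form of $g_{\lm'}$ to that of $g_\lm$. The two Laplacians therefore have the same eigenvalues on each $H_\mu$.
\end{proof}

\section{Proofs of Theorems \ref{maintheorem}, \ref{deformationtheorem} and \ref{pinchingtheorem}}\label{proofs}

The three proofs share the following set-up. Let $T=\T^2$ and let $H$ be $S^1$ or $SU(2)$. Suppose that $G=T\times H$ acts isometrically on $(M,g)$ and has a free orbit $S$ of codimension $d\geq2$. An invariant orthonormal frame $e_1,\dots,e_d$ of the normal bundle and the normal exponential map identify a neighbourhood of $S$ equivariantly with $G\times B$. The coordinates $u_i$ on $B$ are $G$-invariant, and hence so is the cut-off function (\ref{cutoff}).

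Since $T$ is central in $G$, there is a basis $Z_1,Z_2$ of $\ft$ which is orthonormal at every point of $S$. We use it to identify $\ft$ with $\R^2=\C$, and we write the elements of $\ft^*$ as $v\mapsto\re(\bar\mu v)$ with $\mu\in\C$. Put
\[\theta_b:=g(Z_b,\cdot),\qquad z:=u_1+iu_2,\qquad \al:=u_1du_2-u_2du_1.\]
These are all $G$-invariant, and $du_1,du_2,\theta_1,\theta_2$ are orthonormal along $S$. For $v=v_1+iv_2$ we abbreviate $v_1\theta_1+v_2\theta_2$ to $\langle v,\theta\rangle$.

Given constants $s,t\in\R$ and a smooth map $L:H\to\mathrm{End}_\R(\C)$, viewed as a function on $G\times B$, we define
\begin{gather}
\hat g:=g+\chi\Big(-s\big(|z|^2(\theta_1^2+\theta_2^2)+2\al^2\big)+\tfrac43t\,\al\langle z,\theta\rangle\Big),\label{ghat}\\
\lm:=\tfrac23t\,\chi\cdot(Lz)\,\al.\label{lambda}
\end{gather}
For small $\delta$ the tensor $\hat g$ is a $G$-invariant metric on $M$. The form $\lm$ is admissible for $T$. Our metrics will be of the form $\hat g_\lm$.

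For a bivector $\sigma$ at a point of $G\times B$ let
\[a:=(du_1\w du_2)(\sigma),\qquad m_{ib}:=(du_i\w\theta_b)(\sigma),\qquad i,b=1,2.\]
We identify $\ell\in\mathrm{End}_\R(\C)$ with the matrix $\ell_{ib}=\partial(\ell z)_b/\partial u_i$, and we use the Hilbert-Schmidt inner product on $2\times2$ matrices.

\begin{Prop}\label{curvatureprop}
Fix $s,t,L$ and put $\ell:=\mathrm{Id}+L$. As $\delta\to0$ we have $\hat g_\lm\to g$ in $C^1$ and $R_{\hat g_\lm}=R_g+\chi P+o(1)$ uniformly on $M$, where
\begin{equation}\label{P}
P(\sigma)=s\,(6a^2+|m|^2)-2t\,a\langle\ell,m\rangle.
\end{equation}
Moreover $\hat g_\lm=g$ at the points of $S$.
\end{Prop}

\begin{proof}
Writing $\lm=\lm_1Z_1+\lm_2Z_2$, we have
\[\hat g_\lm=\hat g+2\sum_b\lm_b\,\hat g(Z_b,\cdot)+\sum_{b,c}\hat g(Z_b,Z_c)\lm_b\lm_c=g+\chi q+\chi^2q_2+\chi^3q_3,\]
where $q_2,q_3=O(|u|^4)$ are independent of $\delta$ and
\begin{equation}\label{q}
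q=-s\,|z|^2(\theta_1^2+\theta_2^2)-2s\,\al^2+\tfrac23t\cdot2\al\langle\ell z,\theta\rangle.
\end{equation}
By Proposition \ref{cutoffprop} it is enough to show that $P_q=P$ along $S$. Each product of two $2$-forms occurring in (\ref{P}) has vanishing wedge product, so $P$ is an algebraic curvature tensor. Hence we need only consider $\sigma=X\w Y$.

Let $\xi,\eta\in\R^2$ be the values of $(du_1,du_2)$ on $X,Y$, and let $x,y\in\R^2$ be those of $(\theta_1,\theta_2)$. Then
\[a=\xi_1\eta_2-\xi_2\eta_1,\qquad m_{ib}=\xi_iy_b-\eta_ix_b,\qquad\langle\ell,m\rangle=\langle\ell\xi,y\rangle-\langle\ell\eta,x\rangle.\]
The tensor $q$ is a sum of smooth tensors multiplied by quadratic monomials in $u_1,u_2$. Along $S$ both derivatives in (\ref{linearised}) must fall on these monomials. The three terms of (\ref{linearised}) are therefore
\begin{align*}
&\text{for }|z|^2(\theta_1^2+\theta_2^2):&&2\langle\xi,\eta\rangle\langle x,y\rangle-|\xi|^2|y|^2-|\eta|^2|x|^2=-|m|^2,\\
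&\text{for }\al^2:&&-a^2-a^2-a^2=-3a^2,\\
&\text{for }2\al\langle\ell z,\theta\rangle:&&-a\langle\ell,m\rangle-2a\langle\ell\xi,y\rangle+2a\langle\ell\eta,x\rangle=-3a\langle\ell,m\rangle.
\end{align*}
Combining them with the coefficients in (\ref{q}) gives (\ref{P}).
\end{proof}

We shall test (\ref{P}) on the planes at points of $S$ spanned by the orthogonal vectors
\begin{equation}\label{plane}
X_r:=e_1-rZ_2,\qquad Y_r:=e_2+rZ_1,\qquad r\in\R.
\end{equation}
For $\sigma=X_r\w Y_r$ we have $a=1$, $m=r\,\mathrm{Id}$ and $|\sigma|^2=(1+r^2)^2$.

\begin{proof}[Proof of Theorem \ref{maintheorem}]
Write $\T^3=T\times S^1$. The principal orbits of an effective torus action are free, and here they have codimension $n-3\geq2$. So we are in the above set-up with $H=S^1$. Let $w\in S^1\subset\C$ be the coordinate on $H$ and define
\begin{equation}\label{Lpm}
L_+z:=\overline{wz},\qquad L_-z:=wz.
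\end{equation}
Let $\lm_\pm$ be the corresponding forms (\ref{lambda}), and set $g_\pm:=\hat g_{\lm_\pm}$.

We first check isospectrality, for any $s$ and $t$. For $\mu\in\C$ we have
\[\mu\circ\lm_+=\tfrac23t\chi\re(\mu wz)\,\al,\qquad\mu\circ\lm_-=\tfrac23t\chi\re(\bar\mu wz)\,\al.\]
If $\mu=0$ these agree. Otherwise the element $\mu/\bar\mu$ of $H$ pulls the second form back to the first. It is an isometry of $\hat g$ commuting with $T$, so Proposition \ref{torusprop} shows that $g_+$ and $g_-$ are isospectral.

Now take $s=t>0$. Completing the square in (\ref{P}) gives
\begin{equation}\label{square}
P(\sigma)=t\Big(|m-a\ell|^2+(6-|\ell|^2)\,a^2\Big).
\end{equation}
Complex linear and complex antilinear endomorphisms of $\C$ are orthogonal to each other. So for $g_+$ we have
\[|\ell|^2=|\mathrm{Id}|^2+|L_+|^2=4\]
at every point. Hence $P\geq0$, and by Proposition \ref{curvatureprop} the first inequality in (\ref{lower}) holds once $\delta$ is small.

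For $g_-$, consider a point of $S$ where $w=1$. There $\chi=1$, $\ell=2\,\mathrm{Id}$ and $|\ell|^2=8$, so (\ref{square}) gives $P(X_2\w Y_2)=-2t$. Therefore
\begin{equation}\label{negative}
\sec_{g_-}(X_2,Y_2)=\sec_g(X_2,Y_2)-\frac{2t}{25}+o(1).
\end{equation}
Choosing first $t$ large and then $\delta$ small, we obtain (\ref{lower}) together with the $C^1$ bound. Taking $s=t<0$ instead reverses the sign of $P$ and gives (\ref{upper}).
\end{proof}

\begin{Rem}
The singular values of $\mathrm{Id}+L_+$ are $2$ and $0$ for every $w$, while those of $\mathrm{Id}+L_-$ are both equal to $|1+w|$. The largest value attained is $2$ in both cases. This is forced by the hypothesis of Proposition \ref{torusprop}, which matches the two connection forms one direction of $\ft^*$ at a time. The plane spanned by $X_2$ and $Y_2$ involves both directions of $\ft$ at once, and so it detects the second singular value.
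\end{Rem}

To join $L_+$ to $L_-$ we enlarge the circle $H$ to $SU(2)$.

\begin{proof}[Proof of Theorem \ref{deformationtheorem}]
Let $T\times SU(2)$ act on
\[S^n\subset\C\oplus\C\oplus\C^2\oplus\R^{n-7},\]
with $T$ rotating the first two summands and $SU(2)$ acting on the third. The generic orbit is free and has codimension $n-5\geq2$. We identify $H=SU(2)$ with the unit sphere in $\C^2$, with coordinates $(w_1,w_2)$, so that left translations act linearly. For $\tau\in[0,\pi/2]$ put
\[L_\tau z:=\cos\tau\cdot\overline{w_1z}+\sin\tau\cdot w_2z,\]
let $\lm_\tau$ be the corresponding form (\ref{lambda}), and set $g_\tau:=\hat g_{\lm_\tau}$. Then
\[\mu\circ\lm_\tau=\tfrac23t\chi\re\big((\mu\cos\tau\cdot w_1+\bar\mu\sin\tau\cdot w_2)\,z\big)\,\al.\]
The complex linear form $\mu\cos\tau\cdot w_1+\bar\mu\sin\tau\cdot w_2$ has norm $|\mu|$ for every $\tau$, and $SU(2)$ acts transitively on the complex linear forms of a given norm. By Proposition \ref{torusprop} the metrics $g_\tau$ are all isospectral. They depend smoothly on $\tau$, and as $\delta\to0$ they converge to $g$ in $C^1$, uniformly in $\tau$.

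Take $s=t>0$. For $\tau=0$ we have $|\ell|^2=2+2|w_1|^2\leq4$, so $P\geq0$ by (\ref{square}). For $\tau=\pi/2$ we have $\ell=2\,\mathrm{Id}$ where $w_2=1$, so (\ref{negative}) holds at such a point of $S$. Hence $g_+:=g_0$ and $g_-:=g_{\pi/2}$ satisfy (\ref{lower}) if $t$ is large and then $\delta$ is small.
\end{proof}

The metrics $g_+$ above have very large positive curvature near $S$. If we take $s=0$ then we keep control of the curvature from both sides, and we get:

\begin{Th}\label{pinchingtheorem}
Let $n\geq5$ and $0<\kappa<1$. Then there are isospectral metrics $g_+$ and $g_-$ on $S^n$ such that
\[\min\sec_{g_+}>\kappa\max\sec_{g_+}>0,\]
whereas at some point $p$ we have $\min_p\sec_{g_-}<\kappa\max_p\sec_{g_-}$. In particular, neither global nor pointwise quarter-pinching is audible.
\end{Th}

\begin{proof}[Proof of Theorem \ref{pinchingtheorem}]
Let $g$ be the round metric of curvature $1$ and put $\rho:=(1-\kappa)/(1+\kappa)$, so that $\kappa=(1-\rho)/(1+\rho)$. We use the isospectral pair given by (\ref{Lpm}) with $s=0$ and $t=2\rho/5$.

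For $g_+$ we have $|\ell|=2$, so along $S$
\[|P(\sigma)|\leq4t|a||m|\leq2t(a^2+|m|^2)\leq\tfrac45\rho\,|\sigma|^2.\]
On the support of $\chi$ the same bound holds up to an error $o(1)|\sigma|^2$. For small $\delta$ all sectional curvatures of $g_+$ therefore lie in $(1-\rho,1+\rho)$.

For $g_-$, at a point $p\in S$ where $w=1$, the planes (\ref{plane}) have sectional curvature
\[1-\frac{8tr}{(1+r^2)^2}+o(1).\]
For $r=\pm1/\sqrt3$ this equals $1\mp\frac{3\sqrt3}{5}\rho+o(1)$. Since $3\sqrt3>5$, one of these values is less than $1-\rho$ and the other is greater than $1+\rho$ when $\delta$ is small.
\end{proof}

\section{Examples}\label{examples}

\subsection{Positively curved manifolds}
By (\ref{lower}), if $g$ has positive sectional curvature and $\ep$ is small then so does $g_+$. Besides the spheres $S^n$ with $n\geq5$, the following manifolds have positively curved metrics with an effective isometric $\T^3$ action, cf.\ \cite{Ziller2007}: the projective spaces $\C\mathbb P^k$ with $k\geq3$ and $\mathbb H\mathbb P^k$ with $k\geq2$, the Cayley plane, and the positively curved Aloff-Wallach spaces. Each of them thus carries a positively curved metric which is isospectral to a metric with some negative sectional curvature.

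\subsection{Intermediate Ricci and isotropic curvature}
Recall that $\Ric_k>0$ means that $\sum_{j=1}^k\sec(f_0,f_j)>0$ for all orthonormal vectors $f_0,\dots,f_k$. Positive isotropic curvature means that
\[R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0\]
for all orthonormal vectors $f_1,\dots,f_4$. Both conditions follow from the positivity of the curvature operator.

\begin{Prop}
On $S^n$, the condition $\Ric_k>0$ is inaudible for $n\geq5$ and $1\leq k\leq n-3$, and positive isotropic curvature is inaudible for $n\geq6$.
\end{Prop}

\begin{proof}
Take the pair $g_\pm$ from the proof of Theorem \ref{maintheorem} with $g$ round and $s=t>0$. For small $\delta$ the metric $g_+$ has positive curvature operator. At the point used in (\ref{negative}), let $E$ be the orthogonal complement of $e_1,e_2,Z_1,Z_2$. It has dimension $n-4$, and the $4$-tensor $P$ vanishes whenever one of its arguments lies in $E$.

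For $\Ric_k$ take $f_0=X_2/\sqrt5$, $f_1=Y_2/\sqrt5$ and $f_2,\dots,f_k\in E$. For the isotropic curvature take $f_1=X_2/\sqrt5$, $f_3=Y_2/\sqrt5$ and $f_2,f_4\in E$. In both cases $P$ contributes $-2t/25$, so $g_-$ violates the condition when $t$ is large and $\delta$ is small.
\end{proof}

\subsection{Manifolds with boundary}
The proof of Proposition \ref{torusprop} also applies to a compact manifold with boundary. It gives equality of the Neumann spectra, and of the Dirichlet spectra if $H^1$ is replaced by $H^1_0$. The rest of the construction takes place near an orbit, which we may choose in the interior. Applying (\ref{upper}) to a geodesic ball in hyperbolic $n$-space, $n\geq6$, we obtain two Dirichlet and Neumann isospectral metrics on the ball, both hyperbolic near the boundary, such that one has $\sec\leq-1+\ep$ and the other has some sectional curvature greater than $K$. This is a quantitative form of the result of \cite{GordonSzabo2002} quoted in the introduction.

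\section{Ricci and scalar curvature}\label{riccisection}

In the notation of the proof of Proposition \ref{curvatureprop}, the Ricci contraction of (\ref{square}) is
\[X\mapsto t\big(8|\xi|^2+2\langle\ell(i\xi),x\rangle+2|x|^2\big).\]
For $t>0$ this is non-negative for both $g_+$ and $g_-$, since $\ell$ has operator norm at most $2$. So on the sphere both metrics in (\ref{lower}) have positive Ricci curvature. To affect the Ricci and scalar curvatures we use the terms which are quadratic in the curvature of the connection, as in \cite{GGSWW1998}, and then shift the threshold by means of Proposition \ref{cutoffprop}.

\begin{Th}\label{riccitheorem}
Let $(M^n,g)$, $n\geq5$, be closed, with an effective isometric action of $\T^3$. If $\Ric_g>0$, then there are isospectral metrics $g_\pm$ on $M$ such that $\Ric_{g_+}>0$ and $\Ric_{g_-}$ has a negative eigenvalue at some point. If $\scal_g>0$, then there are isospectral metrics $g_\pm$ on $M$ such that $\min\scal_{g_+}>0>\min\scal_{g_-}$.
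\end{Th}

\begin{proof}
We use the set-up of Section \ref{proofs} with $H=S^1$ and $w=e^{i\phi}$. Fix a function $\psi(u)$ with compact support in $B$ and equal to $1$ near $0$. The neighbourhood of $S$ is a principal $T$-bundle over $S^1\times B$. Let $\Om$ be the curvature form of the connection defined by $g$, so that the one defined by $g_\lm$ has curvature $\Om_\lm=\Om+d\lm$.

Suppose that $\lm$ is admissible and vanishes at the points of $S$. Along $S$, O'Neill's formulae \cite[9.36, 9.37]{Besse1987} read
\begin{equation}\label{oneill}
\Ric_{g_\lm}(e_1,e_1)=c_1-\frac12\sum_j|\Om_\lm(e_1,f_j)|^2,\qquad
\scal_{g_\lm}=c_2-\frac14\sum_{i,j}|\Om_\lm(f_i,f_j)|^2,
\end{equation}
where $f_j$ is an orthonormal horizontal frame. The terms $c_1$ and $c_2$ are determined by the metrics on the $T$-orbits and on the quotient. So they are independent of $\lm$, and they are constant on $S$.

Along $S$, the $\C$-valued $1$-form $\beta:=\Om(e_1,\cdot)$ is a constant complex combination of the $n-3\geq2$ forms $d\phi,du_2,\dots,du_d$. We extend it to the neighbourhood of $S$ with the same coefficients. If $\gamma$ is another such combination, replacing $g$ by the $\T^3$-invariant metric $g_{\psi u_1\gamma}$ replaces $\beta$ by $\beta+\gamma$ and does not change the metric at the points of $S$. For small $\gamma$ this preserves the curvature hypothesis. We may therefore assume that the real and imaginary parts of $\beta$ are linearly independent. Equivalently,
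\begin{equation}\label{beta}
|\beta\cdot\beta|<|\beta|^2
\end{equation}
along $S$, where the dot denotes the complex bilinear extension of the metric.

Put
\[\lm_-:=\nu\,\psi\,u_1\,w\beta,\qquad\lm_+:=\overline{\lm_-},\qquad h_\pm:=g_{\lm_\pm},\]
and fix $\nu>0$ so small that $h_\pm$ still satisfy the curvature hypothesis. Along $S$ we have $d\lm_-=\nu w\,du_1\w\beta$. So only the components of $\Om$ involving $e_1$ are changed, and
\[\Om_{\lm_-}(e_1,\cdot)=(1+\nu w)\beta,\qquad\Om_{\lm_+}(e_1,\cdot)=\beta+\nu\bar w\bar\beta.\]
The maxima over $S$ of the squared norms of these two forms are
\[(1+\nu^2)|\beta|^2+2\nu|\beta|^2\qquad\text{and}\qquad(1+\nu^2)|\beta|^2+2\nu|\beta\cdot\beta|\]
respectively. From (\ref{oneill}) and (\ref{beta}) we conclude that
\begin{equation}\label{gap}
\min_S\Ric_{h_-}(e_1,e_1)<\min_S\Ric_{h_+}(e_1,e_1),\qquad\min_S\scal_{h_-}<\min_S\scal_{h_+}.
\end{equation}

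Next let $A$ be a $\T^3$-invariant symmetric $2$-tensor near $S$ with $A(e_2,\cdot)=0$ along $S$. Put $q:=-u_2^2A$ and
\[g_\pm:=(g+\chi q)_{\lm_\pm}.\]
For small $\delta$, $g+\chi q$ is a $\T^3$-invariant metric. For $\mu\neq0$ the element $\mu/\bar\mu$ of $H$ pulls $\mu\circ\lm_-$ back to $\mu\circ\lm_+$, so $g_+$ and $g_-$ are isospectral by Proposition \ref{torusprop}. Since $\lm_\pm=O(|u|)$, we have $g_\pm=h_\pm+\chi q_\pm$, where $q_\pm=q+O(|u|^3)$ is independent of $\delta$. By (\ref{linearised}),
\[P_{q_\pm}(X\w Y)=A(V,V),\qquad V=du_2(X)Y-du_2(Y)X.\]
Contracting this and using Proposition \ref{cutoffprop}, we get
\begin{align}
\Ric_{g_\pm}&=\Ric_{h_\pm}+\chi\big(A+(\tr A)\,du_2^2\big)+o(1),\label{ricshift}\\
\scal_{g_\pm}&=\scal_{h_\pm}+2\chi\tr A+o(1).\label{scalshift}
\end{align}

For the scalar curvature, choose $c>0$ strictly between the second pair of minima in (\ref{gap}) and take $A=-\frac c2du_1^2$. Then $\scal_{h_+}>0$ on $M$ and $\scal_{h_+}+2\tr A>0$ near $S$. As $0\leq\chi\leq1$, (\ref{scalshift}) gives $\scal_{g_+}>0$ for small $\delta$. On the other hand $\scal_{h_-}-c<0$ at some point of $S$, so $\scal_{g_-}$ is negative there.

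For the Ricci curvature, choose $c>0$ strictly between the first pair of minima in (\ref{gap}) and take
\[A=-c\,du_1^2+t\,(g-du_1^2-du_2^2),\qquad t>0.\]
Along $S$ we have $\tr A=(n-2)t-c$, and hence
\[\Ric_{h_+}+A+(\tr A)\,du_2^2\ \geq\ \big(\Ric_{h_+}-c\,du_1^2-c\,du_2^2\big)+t\,(g-du_1^2).\]
The form $g-du_1^2$ is positive semidefinite with kernel $\R e_1$, and the form in brackets is positive on $e_1$. Since $S$ is compact, we can fix $t$ so large that the left hand side is positive definite along $S$, and so also near $S$. Up to $o(1)$, (\ref{ricshift}) expresses $\Ric_{g_+}$ as a convex combination of this tensor and $\Ric_{h_+}>0$. Thus $\Ric_{g_+}>0$ for small $\delta$. Finally,
\[\min_S\Ric_{g_-}(e_1,e_1)=\min_S\Ric_{h_-}(e_1,e_1)-c+o(1),\]
which is negative for small $\delta$.
\end{proof}

\end{document}
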